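\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[british]{babel}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\scal}[2]{\langle #1,#2\rangle}
\newcommand{\En}{\mathcal{E}}
\newcommand{\ii}{\mathbf{i}}
\DeclareMathOperator{\ess}{ess}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\vol}{\widehat{vol}}
\DeclareMathOperator{\ind}{ind}

\newtheorem{thm}{Theorem}[section]
\newtheorem{propo}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\title[The Mumford--Vojta gap principle]{The Mumford--Vojta gap principle at the scale of the essential minimum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11G50, Secondary 11G30, 14G40}

\begin{document}

\begin{abstract}
Let $X$ be a curve of genus $g\ge2$ over $\Qbar$. We prove that two distinct points of $X$ make an angle bounded away from zero for the N\'eron--Tate pairing as soon as their heights exceed an absolute constant times the essential minimum of $X$. No condition on the ratio of the heights is needed. The best previous threshold in Vojta's inequality was larger by a factor of order $g^{17/3}$. The proof uses a form of Zhang's inequality for metrics which are semipositive only along the fibres of a fibration, and a bound for the Arakelov--Green function by an absolute multiple of $\varphi/g$, where $\varphi$ is Zhang's invariant.
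\end{abstract}
\maketitle

\section{Introduction}

Vojta's proof \cite{Vojta} of the Mordell Conjecture, and the bounds for the number of rational points derived from it, rest on two gap principles. By Mumford's inequality \cite{Mumford}, two points of a curve with comparable heights cannot make a small angle in the Jacobian. By Vojta's inequality, neither can two points with very different heights. Both apply only to points whose height exceeds a threshold.

The size of this threshold decides what the method can do. The points below it have to be counted by other means. One known point above it bounds effectively the height of all points in nearby directions, as in the Thue--Siegel principle (see \cite{BomTS}). Vojta's proof was simplified by Bombieri \cite{Bombieri} and by Yuan \cite{YuanVojta}, and made quantitative in any dimension by R\'emond \cite{Remond}. The best published threshold for curves that we know of is due to Yu, Yuan and Zhou \cite{YYZ}. It is larger than the essential minimum of the curve by a factor of order $g^{17/3}$, where $g$ is the genus.

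In this article we remove this factor. We also show that the ranges of the two gap principles overlap, so that they become one statement.

We first fix the setting (see Section~\ref{prelim} for details). Let $X$ be a smooth projective connected curve of genus $g\ge2$ over $\Qbar$, with Jacobian $J$ and canonical class $\omega$, and put $\xi=\omega/(2g-2)$. For $x,y\in X(\Qbar)$ we write $\scal xy$ for the N\'eron--Tate pairing of $x-\xi$ and $y-\xi$, normalised so that $|x|^2=\scal xx$ is the height attached to twice the principal polarisation. We denote by $\omega_a^2>0$ the self-intersection of Zhang's admissible canonical bundle, divided by the degree of the ground field. By \cite{Zhang93} the essential minimum of $|x|^2$ on $X$ lies between $\omega_a^2/(4g-4)$ and $\omega_a^2/(2g-2)$.

The following theorem is the uniform version of Theorem~\ref{explicit}. The latter has small explicit constants and involves one more invariant of $X$; it is the one to use for a given curve.

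\begin{thm}\label{main}
There is an effectively computable absolute constant $C$ with the following properties. Let $x,y\in X(\Qbar)$ with $|x|\ge|y|$.
\begin{enumerate}
\item\label{main1} Let $\frac{4}{3\sqrt g}\le\theta\le1$. If $x\neq y$ and $|y|^2\ge C\theta^{-4}\,\omega_a^2/g$, then
\[ \scal xy<\theta\,|x||y|. \]
\item\label{main2} Let $0<\varepsilon\le1$. If $|y|^2\ge C\varepsilon^{-3}g\,\omega_a^2$ and $|x|\ge\sqrt{g/\varepsilon}\,|y|$, then
\[ |\scal xy|<\frac{1+\varepsilon}{\sqrt g}\,|x||y|. \]
\end{enumerate}
\end{thm}

For comparison, \cite[Theorem 1.9]{YYZ} gives $\scal xy\le\sqrt{1.01/g}\,|x||y|$ when $|y|^2\gg g^{14/3}\omega_a^2$ and $|x|\gg g^{5/2}|y|$. Part \eqref{main2} replaces the exponents $14/3$ and $5/2$ by $1$ and $1/2$. For a fixed angle, part \eqref{main1} lowers the first exponent to $-1$, which is that of the essential minimum, and has no condition on $|x|/|y|$. Our value of $C$ is very large, so the gain in Theorem~\ref{main} is in the dependence on the genus and not in the numerical constants.

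We deduce two corollaries on rational points.

\begin{cor}\label{count}
Let $X$ be defined over a number field $K$ and let $r$ be the rank of $J(K)$. Then
\[ |x|^2<2C\,\omega_a^2/g \]
for all $x\in X(K)$ with at most $8^r$ exceptions, and with at most two exceptions if $r=1$.
\end{cor}

\begin{cor}\label{effective}
Assume that $J(K)$ has rank one and that some $y\in X(K)$ has $|y|^2\ge C\omega_a^2/g$. Then $|x|<\frac32g|y|$ for every $x\in X(K)$.
\end{cor}

These statements do not make the Mordell Conjecture effective. Without a point such as $y$, we have no bound for the heights of the exceptions in Corollary~\ref{count}.

The analytic input is a bound for Green functions. Here $G$ is the Arakelov--Green function, with the sign for which it tends to $+\infty$ on the diagonal, and $\varphi$ is the invariant introduced in \cite{Zhang10}.

\begin{thm}\label{green}
There is an effectively computable absolute constant $c$ such that $G\ge-c\,\varphi/g$ on every compact Riemann surface of genus $g\ge2$.
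\end{thm}

Wilms \cite{Wilms17} bounded $G$ in terms of Faltings' delta invariant. In terms of $\varphi$, the bound in \cite{YYZ} has $g^{11/3}$ in place of $1/g$; we use it for bounded $g$.

\medskip

\emph{Sketch of the proof of Theorem~\ref{main}}: We start from Vojta's divisor on $X\times X$, with admissible metrics as in \cite{YYZ}. We subtract from it the exceptional divisor of a weighted blow-up at $(x,y)$. The argument of Dyson's Lemma \cite{VojtaDyson}, read as a positivity statement in the manner of \cite{EV}, shows that the result $N$ is ample even when its degree is very small. If $x$ and $y$ make a small angle, then the arithmetic self-intersection of $N$ is large, while its essential minimum is small. This would contradict Zhang's inequality if the metric were semipositive, but it is semipositive only along the fibres of the second projection. We prove that Zhang's inequality holds in this case too, with no loss; this is an analogue for line bundles of the arithmetic Bogomolov inequality \cite{MoriwakiBG}. The only analytic quantity left is the infimum of the Green functions. We bound it by multiplying the holomorphic forms by truncations of a Green function, and estimating in terms of $\varphi$ both the holomorphic part of the product and the remainder.

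\section{Preliminaries}\label{prelim}

We recall here the facts that we need on adelic line bundles, admissible metrics and arithmetic volumes.

Let $K$ be a number field over which $X$ has split semistable reduction and the points under consideration are rational. Heights, intersection numbers and volumes are divided by $[K:\Q]$. Accordingly, $\sum_v$ gives weight $1/[K:\Q]$ to each complex embedding and weight $\log N(v)/[K:\Q]$ to each finite place. For a real function $f$ we put $f^\pm=\max(\pm f,0)$.

\subsection{Adelic line bundles}
We use the adelic $\Q$-line bundles of \cite{Zhang95}, written additively. They will all be differences of semipositive ones. A real number $t$ also denotes the trivial bundle with a constant metric of height $t$. If $\ov D$ is a divisor on a surface with Green functions $\psi_v$, then by \cite{CLT}
\begin{equation}\label{induction}
\ov D\cdot\ov A\cdot\ov B=(\ov A\cdot\ov B)|_D+\sum_v\int\psi_v\,c_1(\ov A)_v\,c_1(\ov B)_v,
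\end{equation}
and similarly on a curve. The measures depend only locally on the metrics (see \cite{CLD} for the finite places). If $\pi$ maps the surface onto a curve with general fibre $F$, the projection formula reads
\begin{equation}\label{projection}
\ov D\cdot\pi^*\ov A\cdot\pi^*\ov B=(D\cdot F)(\ov A\cdot\ov B).
\end{equation}
We write $\ess(\ov A)$ for the infimum of the $t$ such that the points of $\ov A$-height at most $t$ are Zariski dense.

\subsection{Heights of points}
We follow \cite{Zhang93}; see also \cite[Appendix A]{YuanBig}. At each place we have the admissible probability measure $\mu_v$ and the admissible Green function $G_v$. We write $G_{x,v}=G_v(x,\cdot)$, so that $\int G_{x,v}\,\mu_v=0$. Put
\[ e=\frac{\omega_a^2}{4g-4},\qquad\gamma_v=-\inf G_v,\qquad\gamma=\sum_v\gamma_v. \]
Then $\gamma_v\ge0$, with equality at the places of good reduction, and
\begin{equation}\label{L1}
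\int G_{x,v}^+\,\mu_v=\int G_{x,v}^-\,\mu_v\le\gamma_v.
\end{equation}

Let $\ov x$ be the divisor $x$ with Green functions $G_{x,v}$, and let $\ov\omega$ be the admissible canonical bundle. Define $\ov\xi$ by $\ov\omega=(2g-2)\ov\xi+e$. It is semipositive with curvature $\mu_v$, and $\ov\xi^2=0$. The bundle $\ov x-\ov\xi$ is flat, so both it and its opposite are semipositive. Let $h$ be the height given by $\ov\xi$. The adjunction formula $\ov x^2=-h_{\ov\omega}(x)$ and the Hodge Index Theorem give
\begin{equation}\label{heights}
h(x)=\frac{|x|^2-e}{2g},\qquad h_{\ov\omega}(x)=\frac{(g-1)|x|^2+e}{g}.
\end{equation}
Thus $\ov L=2g\ov\xi+e$ has height $|x|^2$, and the upper bound for the essential minimum recalled above is
\begin{equation}\label{essL}
\ess(\ov L)\le2e.
\end{equation}

\subsection{Intersections on $X\times X$}\label{square}
An index $1$ or $2$ denotes pull-back by a projection. Let $\ov\Delta$ be the diagonal with Green functions $G_v$. Zhang's invariants are
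\[ \varphi_v=-\int G_v\,c_1(\ov\Delta)_v^2\ge0,\qquad\varphi=\sum_v\varphi_v. \]
Wilms \cite{Wilms22} proved that $\omega_a^2\ge\frac{g-1}{2g+1}\varphi$, that is,
\begin{equation}\label{wilms}
0\le\varphi\le(8g+4)e.
\end{equation}

The following facts are standard (see \cite{Zhang10,deJong,YuanBig}). The bundle $\ov P=\ov\xi_1+\ov\xi_2-\ov\Delta$ has height $\scal xy$ at $(x,y)$. For $m\in\Q$, the bundle $m^2\ov L_1+2m\ov P+\ov L_2$ is the pull-back of a canonically metrised ample symmetric class on $J$, hence is semipositive. Along either projection, the Deligne pairing of $\ov P$ with itself is $-\ov L$. In particular both marginals of $c_1(\ov P)_v^2$ equal $-2g\mu_v$. We have $P^2=-2g$ and $P\cdot\xi_k=0$ for $k=1,2$, and
\begin{equation}\label{numbers}
\ov\xi_1\ov\xi_2\ov P=0,\qquad\ov\xi_k\ov P^2=-e,\qquad\ov P^3=\varphi-(4g+2)e.
\end{equation}
The last formula comes from $\ov\xi_k\ov\Delta^2=-e$ and $\ov\Delta^3=\omega_a^2-\varphi$. Products containing $\ov\xi_k^2$ vanish by \eqref{projection}.

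If $\ov B$ is semipositive on $X$, then
\begin{equation}\label{flat}
c_1(\ov P)_v\,c_1(\ov B_k)_v=0.
\end{equation}
Indeed, for $k=2$ the measure $\bigl(m^2c_1(\ov L_1)_v+2m\,c_1(\ov P)_v\bigr)c_1(\ov B_2)_v$ is positive for all $m$, and we let $m$ tend to $0$ from either side.

For $x\ne y$ the $\ov\Delta$-height of $(x,y)$ is at least $-\gamma$. This gives Mumford's inequality in the form
\begin{equation}\label{mumford}
\scal xy\le\frac{|x|^2+|y|^2}{2g}+\gamma.
\end{equation}

\subsection{Arithmetic volumes}
Let $\ov M$ be a hermitian $\Q$-line bundle on a projective model of a surface over $K$. Its volume $\vol(\ov M)$ is the limit of $6n^{-3}$ times the logarithm of the number of sections of $n\ov M$ of norm at most $1$. It is \emph{effective} if some multiple has a non-zero such section. It is \emph{nef} if it is semipositive and its height is non-negative; then $\vol(\ov M)=\ov M^3$. The product of an effective class and two nef classes is non-negative. We use the following results of Moriwaki \cite{MoriwakiVol}, Yuan \cite{YuanVol} and Chen \cite{Chen}.

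\begin{thm}\label{chen}
Let $\ov B$ be nef. The function $t\mapsto\vol(\ov M-t\ov B)$ extends continuously to $\R$, and its cube root is concave on the interval where it is positive. At a rational point $t$ of this interval its derivative is
\[ -3\sup\ov A^2\cdot\ov B. \]
The supremum is over the nef classes $\ov A$ on birational modifications of the model such that $\ov M-t\ov B-\ov A$ is effective.
\end{thm}

\section{Bounds for degrees and heights on a blow-up}

\subsection{Zhang's inequality on a fibred surface}
For a semipositive $\ov N$, the next statement is the lower bound for the essential minimum in \cite{Zhang95}. We show that one may subtract a semipositive bundle coming from the base.

\begin{propo}\label{fibred}
Let $\pi:S\to X$ be a surjective morphism from a normal projective geometrically integral surface over $K$. Let $\ov M$ on $S$ and $\ov B$ on $X$ be semipositive, with $\deg B>0$. Put $\ov N=\ov M-\pi^*\ov B$ and assume that $N$ is ample. Then
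\[ \ov N^3\le3N^2\,\ess(\ov N). \]
\end{propo}

\begin{proof}
Both sides are continuous under uniform convergence of semipositive metrics on $M$ and $B$, so we may assume that these come from models. Adding a constant $t$ to $\ov N$ adds $3tN^2$ to both sides. As $M$ and $B$ are ample, their heights are bounded below, and so we may assume that $\ov M$ and $\ov B$ are nef.

For a large constant $\lambda$ and $0\le t\le1$ put
\[ \ov M_t=\ov M+\lambda-t\pi^*\ov B,\qquad f(t)=\vol(\ov M_t),\qquad q(t)=\ov M_t^3. \]
We take $\lambda\ge\ov B^2/\deg B$. Since $M_t^2\ge N^2>0$, we may also assume that $q>0$ on $[0,1]$, and that $\ess(\ov M_1)>0$. We have $f(0)=q(0)$.

Suppose that $\ov M_t=\ov A+\ov D$ on some modification, with $\ov A$ nef and $\ov D$ effective. Using first that $\ov A$, $\ov M$ and $\ov B$ are nef, and then \eqref{projection}, we get
\begin{align*}
(\ov M_t^2-\ov A^2)\cdot\pi^*\ov B&=\ov D\cdot(\ov A+\ov M+\lambda-t\pi^*\ov B)\cdot\pi^*\ov B\\
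&\ge(D\cdot F)(\lambda\deg B-t\ov B^2)\ge0.
\end{align*}
By Theorem~\ref{chen} we have $f'(t)\ge-3\ov M_t^2\cdot\pi^*\ov B=q'(t)$ at each rational $t$ with $f(t)>0$. By the concavity of $f^{1/3}$, the same holds for the one-sided derivatives at real $t$. Hence $f-q$ is non-decreasing as long as $f>0$. As $q>0$, it follows that $f\ge q$ on all of $[0,1]$. In particular
\[ \vol(\ov M_1)\ge\ov N^3+3\lambda N^2. \]

Put $\epsilon=\ess(\ov M_1)=\ess(\ov N)+\lambda$. A non-zero integral section of $n\ov M_1$ has norm at least $\exp(-n\epsilon)$, as one sees by evaluating it at points outside its divisor. The lattice of sections has rank $[K:\Q]h^0(nN)$, so at most $(1+2\exp(n\epsilon))^{[K:\Q]h^0(nN)}$ sections have norm at most $1$. This gives $\vol(\ov M_1)\le3N^2\epsilon$, and the statement follows.
\end{proof}

\subsection{An ample divisor of small degree}
For the rest of this section we fix $x,y\in X(K)$ and positive rational numbers $a,b,d_1,d_2$ such that
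\begin{equation}\label{parameters}
ga\le d_1\le1,\qquad b<d_2,\qquad ab\le1,\qquad 2d_1d_2=2g+ab+2gd_1^2.
\end{equation}
These conditions imply
\begin{equation}\label{sizes}
d_2\ge g/d_1+gd_1\ge2g,\qquad g\le d_1d_2\le2g+\tfrac12.
\end{equation}
Vojta's divisor is
\[ \ov V=d_1\ov\xi_1+d_2\ov\xi_2\pm\ov P, \]
with the sign chosen so that $h_{\ov V}(x,y)=d_1h(x)+d_2h(y)-|\scal xy|$.

Let $U=a(\{x\}\times X)$ and $W=b(X\times\{y\})$. Choose $n\ge1$ with $na$ and $nb$ integral. Let $S$ be the normalised blow-up of $X\times X$ along $nU\cap nW$, and let $nE$ be the exceptional Cartier divisor. This is a weighted blow-up, and $E$ has irreducible support. We omit pull-backs to $S$ from the notation. The effective divisors $U-E$ and $W-E$ are disjoint, so $E^2=-ab$.

Let $z_1,z_2$ be local parameters at $x,y$, and let $\ind$ be the monomial valuation with $\ind z_1=1/a$ and $\ind z_2=1/b$. The strict transform of a curve $Z$ is $Z-\ind(Z)E$. Consequently two germs without a common component meet at $(x,y)$ with multiplicity at least $ab$ times the product of their indices.

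\begin{lem}\label{ample}
The class $N=V-E$ is ample, and $N^2=2gd_1^2$.
\end{lem}

\begin{proof}
We have $N^2=2d_1d_2-2g-ab=2gd_1^2$ and $N\cdot E=ab$. The degree of $N$ on the strict transform of a fibre of either projection is one of $d_1$, $d_2$, $d_1-a$, $d_2-b$, and these are positive.

Let $Z\subset X\times X$ be any other irreducible curve over $\Qbar$, with local equation $f$ at $(x,y)$, and let $m=\ind f$. Write $Z\equiv n_1\xi_1+n_2\xi_2+Z'$ with $Z'$ orthogonal to $\xi_1$ and $\xi_2$. Then $n_1=Z\cdot\xi_2\ge1$, and restricting $f$ to $z_2=0$ shows that $am\le n_1$.

Differentiating the local equations of $Z$ in the second variable gives a section of $(Z+\omega_2)|_Z$. It is non-zero because $Z$ is not a fibre. Since $\ind(\partial f/\partial z_2)\ge m-1/b$, we obtain
\[ Z^2+(2g-2)n_1\ge ab\,m(m-1/b)\ge ab\,m^2-n_1. \]
Therefore
\[ -Z'^2+ab\,m^2\le2n_1n_2+(2g-1)n_1<2n_1(n_2+gn_1). \]
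By the Hodge Index Theorem $(P\cdot Z)^2\le-2gZ'^2$. Using the Cauchy--Schwarz inequality and $2g+ab=2d_1(d_2-gd_1)$, we find
\begin{align*}
|P\cdot Z|+ab\,m&\le\sqrt{2g+ab}\,\sqrt{-Z'^2+ab\,m^2}\\
&<2\sqrt{d_1(n_2+gn_1)\cdot(d_2-gd_1)n_1}\le d_1n_2+d_2n_1.
\end{align*}
Thus $N\cdot(Z-mE)=d_1n_2+d_2n_1\pm P\cdot Z-ab\,m>0$, and the Nakai--Moishezon criterion applies.
\end{proof}

\subsection{A bound for the arithmetic self-intersection}
Let $\ov y^+$ be the divisor $y$ with the truncated Green functions $G_{y,v}^+$. We put $\ov U=a\ov x_1$ and $\ov W=b\ov y^+_2$. Let $\ov E$ be the divisor $E$ with Green functions
\[ \psi_v(x',y')=\min\bigl(aG_{x,v}(x'),\,bG^+_{y,v}(y')\bigr), \]
and let $\ov N=\ov V-\ov E$. Note that
\begin{equation}\label{psi}
\psi_v\ge-a\gamma_v,\qquad|\psi_v(x',y')|\le a|G_{x,v}(x')|.
\end{equation}

\begin{lem}\label{upper}
We have $\ov N^3\le d_2(10e+2\gamma)$.
\end{lem}

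\begin{proof}
We check the hypothesis of Proposition~\ref{fibred} for the second projection $\pi:S\to X$. We describe metrics by their local weights, and write $s_D$ for the canonical section of a divisor $D$. A semipositive weight on an ample bundle is a uniform limit of weights $\frac1k\log\max_l|s_l|$, where the $s_l$ generate the $k$-th power, and any such limit is semipositive.

The weight of $\ov y^+$ is the maximum of the weight of $\ov y$ and $\log|s_y|$, so $\ov y^+$ is semipositive. If $\phi_U$ and $\phi_W$ are the weights of $\ov U$ and $\ov W$, then $\ov Q=\ov U+\ov W-\ov E$ has weight
\[ \max(\phi_U+\log|s_W|,\ \phi_W+\log|s_U|)-\log|s_E|. \]
The sections $s_U/s_E$ and $s_W/s_E$ have no common zero, so $\ov Q$ is semipositive for the same reason. With $\ov B=b\ov y^++t\ov\xi$ we have
\[ \ov N+\pi^*\ov B=\bigl((d_1-a)\ov\xi_1+(d_2+t)\ov\xi_2\pm\ov P\bigr)-a(\ov x-\ov\xi)_1+\ov Q. \]
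Since $d_1>a$, this is semipositive for large $t$ by Section~\ref{square}. Hence $\ov N^3\le6gd_1^2\ess(\ov N)$.

By \eqref{essL}, for every $\epsilon>0$ the points $(x',y')$ with $|x'|^2,|y'|^2\le2e+\epsilon$ are Zariski dense. So \eqref{heights} and \eqref{psi} give
\[ \ess(\ov N)\le\frac{(d_1+d_2)e}{2g}+2e+a\gamma. \]
Thus $\ov N^3\le(3+3d_2+12g)e+6\gamma$, and we conclude with $d_2\ge2g\ge4$.
\end{proof}

\begin{lem}\label{lower}
We have
\[ \ov N^3\ge ab\Bigl(3|\scal xy|-\Bigl(\frac{3d_1}{2g}+a\Bigr)|x|^2-\Bigl(\frac{3d_2}{2g}+b\Bigr)|y|^2\Bigr)-d_2(7e+16\gamma). \]
\end{lem}

\begin{proof}
At each place the minimum of the Green functions of $\ov U-\ov E$ and $\ov W-\ov E$ is identically zero. Hence $\ov W-\ov E$ is trivial, with its metric, on the open set where the first Green function is positive, and this set contains $U-E$. By \eqref{induction}, the product of $(\ov U-\ov E)(\ov W-\ov E)$ with any class is zero. We may therefore replace $\ov E^2$ by $\ov E(\ov U+\ov W)-\ov U\,\ov W$ when we expand $(\ov V-\ov E)^3$. This gives
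\begin{equation}\label{expansion}
\ov N^3=\ov V^3-3\ov V\,\ov U\,\ov W+\ov U^2\ov W+\ov U\,\ov W^2-R,
\end{equation}
where
\[ R=\ov E\cdot\bigl(3\ov V^2-3\ov V(\ov U+\ov W)+\ov U^2+\ov U\,\ov W+\ov W^2\bigr). \]

By \eqref{wilms} and \eqref{numbers} we have $|\ov P^3|\le(4g+2)e$, and so
\[ \ov V^3\ge-(3d_1+3d_2+4g+2)e\ge-7d_2e. \]

We compute $\ov V\,\ov U\,\ov W$ by applying \eqref{induction} to $\ov U$. By \eqref{flat} the first marginal of $c_1(\ov V)_vc_1(\ov W)_v$ is $bd_1\mu_v$, so the integrals vanish. The restriction of $\ov V$ to $\{x\}\times X$ has curvature $d_2\mu_v$. Hence, by \eqref{L1},
\[ \ov V\,\ov U\,\ov W=ab\Bigl(h_{\ov V}(x,y)+d_2\sum_v\int G_{y,v}^+\,\mu_v\Bigr)\le ab\,h_{\ov V}(x,y)+d_2\gamma. \]

The metrics of $\ov y^+$ and $\ov y$ agree near $y$, and $\ov y^+$ has non-negative Green functions and curvature. So $(\ov y^+)^2\ge\ov y^2$, and \eqref{projection} gives
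\[ \ov U^2\ov W+\ov U\,\ov W^2\ge-ab\bigl(a\,h_{\ov\omega}(x)+b\,h_{\ov\omega}(y)\bigr). \]

As $E$ is contracted to a point, \eqref{induction} expresses $R$ as a sum of integrals of the $\psi_v$. The terms with $\ov U^2$ and $\ov W^2$ vanish. The bundle $\ov A=\frac12(\ov L_1+\ov L_2)+\ov P$ is semipositive, and by \eqref{flat}
\[ c_1(\ov V)_v^2=c_1(\ov A)_v^2+(2d_1d_2-2g^2)\,c_1(\ov\xi_1)_vc_1(\ov\xi_2)_v. \]
The measures attached to $\ov A^2$, $\ov\xi_1\ov\xi_2$, $\ov V\,\ov U$, $\ov V\,\ov W$ and $\ov U\,\ov W$ are positive. Their first marginals are $\mu_v$ multiplied respectively by $2g^2-2g$, $1$, $ad_2$, $bd_1$ and $ab$. By \eqref{sizes} we have $|2d_1d_2-2g^2|\le2g^2-2g$, and $ad_2$ and $bd_1$ are at most $2g+\frac12$. So \eqref{psi} and \eqref{L1} give
\[ |R|\le2a\gamma\bigl(6(2g^2-2g)+6(2g+\tfrac12)+1\bigr)\le26g^2a\gamma\le13d_2\gamma. \]

We insert these four estimates in \eqref{expansion} and use \eqref{heights}. The terms in $e$ coming from \eqref{heights} add up to $ab\bigl(\frac32(d_1+d_2)-a-b\bigr)e/g\ge0$ and may be dropped. This gives the statement.
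\end{proof}

\section{The proof of the main inequality}

We now compare the two bounds of the previous section and choose the parameters.

\begin{thm}\label{parametric}
Let $x,y\in X(\Qbar)$ with $|y|>0$, and put $\rho=|x|/|y|$. Let $\alpha,s$ be real numbers with $0<\alpha\le s\le\min(1,\rho/g)$. If
\[ |y|^2\ge\frac{50(e+\gamma)}{\alpha^3s}, \]
then
\[ \frac{|\scal xy|}{|x||y|}<\frac12\Bigl(s+\frac1{gs}+\frac{gs}{\rho^2}\Bigr)+\alpha. \]
\end{thm}

\begin{proof}
Lemmas~\ref{upper} and~\ref{lower} give
\begin{equation}\label{master}
ab\Bigl(3|\scal xy|-\Bigl(\frac{3d_1}{2g}+a\Bigr)|x|^2-\Bigl(\frac{3d_2}{2g}+b\Bigr)|y|^2\Bigr)\le18d_2(e+\gamma).
\end{equation}
By continuity this holds for all real parameters satisfying \eqref{parameters}. We take
\[ a=\frac\alpha\rho,\qquad b=\alpha\rho,\qquad d_1=\frac{gs}\rho,\qquad d_2=\frac\rho s+\frac{\alpha^2\rho}{2gs}+\frac{g^2s}\rho. \]
Then \eqref{parameters} holds, and \eqref{sizes} gives $d_2\le9\rho/(4s)$. We divide \eqref{master} by $|x||y|=\rho|y|^2$ and use $3\alpha^2/(4g^2s)\le3\alpha/16$. The result is
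\[ \alpha^2\Bigl(3\frac{|\scal xy|}{|x||y|}-\frac32\Bigl(s+\frac1{gs}+\frac{gs}{\rho^2}\Bigr)-\frac{35}{16}\alpha\Bigr)\le\frac{81(e+\gamma)}{2s|y|^2}. \]
If the conclusion failed, the left-hand side would be at least $13\alpha^3/16$. Then $\alpha^3s|y|^2\le\frac{648}{13}(e+\gamma)<50(e+\gamma)$, against the hypothesis.
\end{proof}

This theorem applies to ratios $\rho$ which are still within the range of Mumford's inequality. We can therefore join the two.

\begin{thm}\label{explicit}
Let $x,y\in X(\Qbar)$ with $|x|\ge|y|$.
\begin{enumerate}
\item\label{ex1} Let $\frac4{3\sqrt g}\le\theta\le1$ and assume that $|y|^2\ge2\cdot10^4\,\theta^{-4}(e+\gamma)$. If $|x|\ge\frac32g\theta|y|$, then $|\scal xy|<\theta|x||y|$. If $x\ne y$, then $\scal xy<\theta|x||y|$.
\item\label{ex2} Let $0<\varepsilon\le1$. If $|y|^2\ge400\,\varepsilon^{-3}g^2(e+\gamma)$ and $|x|\ge\sqrt{g/\varepsilon}\,|y|$, then $|\scal xy|<(1+\varepsilon)g^{-1/2}|x||y|$.
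\end{enumerate}
\end{thm}

\begin{proof}
In part \eqref{ex1} we have $1/(g\theta)\le9\theta/16$. Suppose first that $\rho\ge\frac32g\theta$. We apply Theorem~\ref{parametric} with $s=3\theta/4$ and $\alpha=5\theta/32$. Then $50/(\alpha^3s)<2\cdot10^4\,\theta^{-4}$, and
\[ \frac12\Bigl(s+\frac1{gs}+\frac{gs}{\rho^2}\Bigr)+\alpha\le\frac\theta2\Bigl(\frac34+\frac34+\frac3{16}\Bigr)+\frac{5\theta}{32}=\theta. \]
If instead $1\le\rho\le\frac32g\theta$ and $x\ne y$, then \eqref{mumford} gives
\[ \frac{\scal xy}{|x||y|}\le\frac{\rho+\rho^{-1}}{2g}+\frac\gamma{|y|^2}\le\frac{3\theta}4+\frac{3\theta}{16g}+\frac{\theta^4}{2\cdot10^4}<\theta. \]
Part \eqref{ex2} is Theorem~\ref{parametric} with $s=g^{-1/2}$ and $\alpha=\varepsilon s/2$.
\end{proof}

\section{A lower bound for the Green functions}

In this section we prove that $\gamma_v\le c\,\varphi_v/g$ at every place. The place is fixed, and we omit it from the notation.

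\subsection{Finite places}
Here the bound follows from known results on metrised graphs.

\begin{lem}\label{finite}
At a finite place we have $\gamma\le6\varphi/g$.
\end{lem}

\begin{proof}
The function $G$ is the sum of a non-negative intersection number and of the Green function $g_\mu$ of the reduction graph. Put $\lambda=\int g_\mu(z,z)\,\mu(z)$. The resistance
\[ r(p,q)=g_\mu(p,p)-2g_\mu(p,q)+g_\mu(q,q) \]
satisfies $r(p,q)\le r(p,z)+r(z,q)$. Integrating in $z$ against $\mu$ gives $g_\mu(p,q)\ge-\lambda$.

Let $\delta$ be the length of the graph, $\epsilon$ Zhang's epsilon invariant, and $\tau\ge0$ the tau constant. The formulae for $\epsilon$ and $\varphi$ in \cite{Zhang10} give $12g\lambda=\delta+\epsilon+4\varphi$. Moreover $\delta+4\varphi-2\epsilon=12\tau$ by \cite{deJong}, and $\delta\le39\varphi$ by \cite[Theorem 2.11]{Cinkir}. Hence $12g\lambda\le\frac32\delta+6\varphi\le72\varphi$.
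\end{proof}

\subsection{Level sets}
From now on $X$ is a compact Riemann surface. We normalise $d^c$ so that $dd^cG_y=\mu-\delta_y$. For a Lipschitz function $f$, possibly vector-valued, we put
\[ \En(f)=\frac1{2\pi}\int|\nabla f|^2,\qquad\Var(f)=\int\Bigl|f-\int f\mu\Bigr|^2\mu. \]
For real $f$ we have $\En(f)=\int df\wedge d^cf$. Define
\[ \kappa=\max_y\int|G_y|\,\mu. \]
By Schur's test, the Green operator has norm at most $\kappa$ on $L^2(\mu)$. Hence
\begin{equation}\label{poincare}
\Var(f)\le\kappa\,\En(f).
\end{equation}
By Yang and Yau \cite{YY}, the first eigenvalue of a metric of area one on $X$ is at most $8\pi(g+1)$. So \eqref{poincare} implies
\begin{equation}\label{yangyau}
g\kappa\ge\frac g{4(g+1)}\ge\frac16.
\end{equation}

The function $G_y$ is real analytic and strictly subharmonic away from $y$. For $s\in\R$ we therefore have
\[ dd^c\min(G_y,s)=\mu|_{\{G_y<s\}}-\sigma_s, \]
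where $\sigma_s$ is a positive measure on $\{G_y=s\}$ of mass $\mu(G_y<s)\le1$. The coarea formula gives $dG_y\wedge d^cG_y=\int\sigma_s\,ds$. Thus the energy of $G_y$ on $\{s<G_y<t\}$ is at most $t-s$, and
\begin{equation}\label{negative}
\En(G_y^-)=\int G_y^-\,\mu\le\kappa/2.
\end{equation}
For $s\ge0$ and a Lipschitz function $w\ge0$, integration by parts now gives
\begin{equation}\label{trace}
\int w\,\sigma_s\le\int w\,\mu+\sqrt{(\kappa/2+s)\,\En(w)}.
\end{equation}

\begin{lem}\label{sup}
We have $\gamma\le2\kappa$.
\end{lem}

\begin{proof}
Green's formula for the function $G_y^-$ reads
\[ G_y^-(x)=\int G_y^-\,\mu+\int_{\{G_y<0\}}G_x\,\mu-\int G_x\,\sigma_0\le\kappa+\int G_x^-\,\sigma_0. \]
The last integral is at most $\kappa$ by \eqref{negative} and \eqref{trace}.
\end{proof}

It remains to bound $\kappa$. We fix a point $y$ which attains it, and put
\[ p(s)=\mu(G_y>s),\qquad s_0=200g\kappa. \]
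Then $\int_0^\infty p(s)\,ds=\kappa/2$, and so $p(s)\le\kappa/(2s)$ for $s>0$.

\begin{lem}\label{tail}
We have $p(0)\le2/3$ and $\int_{2s_0}^\infty p(s)\,ds\le\kappa/8$.
\end{lem}

\begin{proof}
Let $m=1-p(0)$. By the Cauchy--Schwarz inequality, $\Var(G_y^-)\ge(1/m-1)\kappa^2/4$. By \eqref{poincare} and \eqref{negative} this variance is at most $\kappa^2/2$. Hence $m\ge1/3$.

Next we show that every loop in $\{G_y>2s_0\}$ is homologically trivial in $X$. Suppose that one is not, and let $\zeta\ne0$ be the real harmonic form dual to it. On the complement of the loop we have $\zeta=d\vartheta$ for a real function $\vartheta$. Scale $\zeta$ so that $\nu=\frac1{2\pi}\zeta\wedge*\zeta$ has mass one. As $\zeta$ is the real part of a holomorphic form, $\nu\le g\mu$. In particular $\nu(G_y>s_0)\le1/400$. We add a constant to $\vartheta$ so that the subsets of $\{G_y\le s_0\}$ where $\vartheta\ge0$ and where $\vartheta\le0$ both have $\nu$-measure at least $0.49$.

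Let $\chi$ be equal to $1$ where $G_y\le s_0$, equal to $0$ where $G_y\ge2s_0$, and affine in $G_y$ in between. Then $\En(\chi)\le1/s_0$. Put $\ell=\sqrt{s_0}/10$ and $k=\max(-\ell,\min(\vartheta,\ell))$. The function $\chi k$ is Lipschitz on $X$, and $\En(\chi k)\le(1+\frac1{10})^2=1.21$. Since $*\zeta$ is closed,
\[ \int_{\{|\vartheta|<\ell\}}\chi\,\nu=-\frac1{2\pi}\int k\,d\chi\wedge*\zeta\le\ell\sqrt{\En(\chi)}\le\frac1{10}. \]
So $\chi k$ takes each of the values $\ell$ and $-\ell$ on a set of $\nu$-measure at least $0.39$. It follows that $g\Var(\chi k)\ge0.78\,\ell^2=1.56\,g\kappa$, which contradicts \eqref{poincare}.

Hence every holomorphic form $\eta$ is exact on $\{G_y>2s_0\}$. For a regular value $s>2s_0$, let $A(s)$ be the area of $\{G_y>s\}$ and $l(s)$ the length of its boundary for the flat metric $|\eta|$. A primitive of $\eta$ maps each boundary component to a closed plane curve, so the isoperimetric inequality gives $A\le l^2/(4\pi)$. The coarea formula and the Cauchy--Schwarz inequality give $l^2\le-2\pi A'$, because $\sigma_s$ has mass at most one. Thus $A'\le-2A$. Summing over an orthonormal basis of forms, we get $p'\le-2p$ for almost all $s>2s_0$. Therefore
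\[ \int_{2s_0}^\infty p(s)\,ds\le\frac{p(2s_0)}2\le\frac\kappa{8s_0}, \]
and $s_0\ge1$ by \eqref{yangyau}.
\end{proof}

\subsection{Multiplication of holomorphic forms}
We give $(1,0)$-forms the norm $\|\eta\|^2=\ii\int\eta\wedge\bar\eta$, where $\ii^2=-1$. Let $\eta_1,\dots,\eta_g$ be an orthonormal basis of the holomorphic forms, and put
\[ \Omega_{mn}=\ii\,\eta_m\wedge\bar\eta_n,\qquad\Psi_{mn}(x)=\int G_x\,\Omega_{mn}. \]
Then $\sum_m\Omega_{mm}=g\mu$ and $-dd^c\Psi=\Omega-\mu I$. Since $c_1(\ov\Delta)^2=2\mu\otimes\mu-2\sum\Omega_{mn}\otimes\Omega_{nm}$, we have
\begin{equation}\label{phienergy}
\En(\Psi)=\varphi/2.
\end{equation}
Matrices are given the Hilbert--Schmidt norm.

Let $f$ be a real Lipschitz function. We decompose $f\eta_m$ orthogonally as the sum of a holomorphic form and of $\partial u_m$, where $u_m$ is a $C^1$ function with $\int u_m\mu=0$. Put $u=(u_1,\dots,u_g)$ and
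\[ T(f)=\int f\,(\Omega-\mu I),\qquad H(f)=\sum_m\|\partial u_m\|^2=\pi\En(u). \]
These are the traceless part of the Toeplitz operator of $f$ and the squared norm of its Hankel operator. As $\sum_m\|f\eta_m\|^2=g\int f^2\mu$, Pythagoras' theorem gives
\begin{equation}\label{pythagoras}
g\Var(f)=\|T(f)\|^2+H(f).
\end{equation}

We apply this to dyadic truncations of $G_y$. Let $t_0=0$ and $t_k=2^{k-4}\kappa$ for $k\ge1$. For $k\ge0$ put
\[ \tau_k=t_{k+1}-t_k,\qquad f_k=\min\bigl(1,(G_y-t_k)^+/\tau_k\bigr). \]
We have $\kappa\le8\tau_k$ and $\tau_{k+1}=t_{k+1}\le2\tau_k$.

\begin{lem}\label{hankel}
We have $\sum_k\tau_k\|T(f_k)\|^2\le\varphi/2$, and for each $k$
\[ H(f_k)\le6\,\tau_k^{-1/2}\bigl(\sqrt\varphi+\sqrt\kappa\bigr). \]
\end{lem}

\begin{proof}
The functions $\sqrt{\tau_k}f_k$ are orthogonal for $\En$ and have energy at most one. Since $T(f)=\int df\wedge d^c\Psi$, the first claim follows from Bessel's inequality and \eqref{phienergy}.

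Now let $f=f_k$, let $u$ be as above, and put $\beta=\sum_m\bar u_m\eta_m$. By orthogonality and Stokes' theorem,
\[ H(f)=\ii\sum_m\int f\eta_m\wedge d\bar u_m=\ii\int df\wedge\beta. \]
The Cauchy--Schwarz inequality, on the set where $u\ne0$, gives
\begin{equation}\label{CS}
H(f)^2\le\pi\int|u|\,df\wedge d^cf\cdot\int|u|^{-1}\,\ii\,\beta\wedge\bar\beta.
\end{equation}
By \eqref{poincare} we have $\int|u|\mu\le\sqrt{\kappa\En(u)}$. Moreover $df\wedge d^cf=\tau_k^{-2}\int_{t_k}^{t_{k+1}}\sigma_s\,ds$ and $\En(|u|)\le\En(u)$. So \eqref{trace} bounds the first integral in \eqref{CS} by
\[ \tau_k^{-1}\bigl(\sqrt\kappa+\sqrt{\kappa/2+t_{k+1}}\bigr)\sqrt{\En(u)}\le6\,\tau_k^{-1/2}\sqrt{\En(u)}. \]

For the second integral we use the matrix $Y_{mn}=\bar u_mu_n/|u|$, extended by $0$ where $u=0$. It is a $\sqrt2$-Lipschitz function of $u$, as one checks separately in the radial and spherical directions. So $\En(Y)\le2\En(u)$. The trace of $Y$ is $|u|$, and by \eqref{phienergy}
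\begin{align*}
\int|u|^{-1}\,\ii\,\beta\wedge\bar\beta=\sum_{m,n}\int Y_{mn}\Omega_{mn}
&=\sum_{m,n}\int dY_{mn}\wedge d^c\Psi_{mn}+\int|u|\,\mu\\
&\le\bigl(\sqrt\varphi+\sqrt\kappa\bigr)\sqrt{\En(u)}.
\end{align*}
We insert both bounds in \eqref{CS} and use $H(f)=\pi\En(u)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{green}]
Let $n$ be the least integer with $t_{n+1}\ge2s_0$. By Lemma~\ref{tail},
\[ \frac\kappa2=\int_0^\infty p(s)\,ds\le\frac\kappa8+\sum_{k=0}^{n-1}\tau_{k+1}\,p(t_{k+1})+\frac\kappa8. \]
By the same lemma $f_k$ vanishes on a set of measure at least $1/3$. Hence $\Var(f_k)\ge\frac13\int f_k^2\mu\ge\frac13p(t_{k+1})$, and so $\kappa\le24\sum_{k<n}\tau_k\Var(f_k)$. Since $t_n<400g\kappa$, we also have
\[ \sum_{k<n}\sqrt{\tau_k}\le\sum_{k=1}^n\sqrt{t_k}\le69\sqrt{g\kappa}. \]
Now \eqref{pythagoras} and Lemma~\ref{hankel} give
\[ g\kappa\le12\varphi+10^4\sqrt{g\kappa}\,\bigl(\sqrt\varphi+\sqrt\kappa\bigr). \]

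If $g\ge4\cdot10^8$, then $10^4\sqrt g\,\kappa\le g\kappa/2$. It follows that $g\kappa\le5\cdot10^8\varphi$, and Lemma~\ref{sup} gives $\gamma\le10^9\varphi/g$.

For smaller $g$ we use \cite[Theorem 1.12]{YYZ}. It states that for any points $x_1,\dots,x_m$ of $X$
\[ \sum_{j<k}G(x_j,x_k)\ge-\bigl(4\cdot10^3g^{1/3}m\log m+1.32\cdot10^{10}g^{11/3}m\bigr)\varphi. \]
With $m=2$ this gives $\gamma\le3\cdot10^{10}g^{11/3}\varphi$. So the theorem holds with $c=3\cdot10^{10}(4\cdot10^8)^{14/3}$.
\end{proof}

\section{Proof of Theorem~\ref{main} and of the corollaries}

We return to a curve over a number field. We sum the bounds of Lemma~\ref{finite} and Theorem~\ref{green} over all places and apply \eqref{wilms}. This gives $\gamma\le c\varphi/g\le10ce$, and therefore
\[ e+\gamma\le(1+10c)\frac{\omega_a^2}{2g}. \]
Theorem~\ref{main} now follows from Theorem~\ref{explicit}, with $C=10^4(1+10c)$.

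For Corollary~\ref{count} we take $\theta=0.95$, which is allowed for every $g\ge2$ and has $\theta^{-4}<2$. The exceptional points give unit vectors $(x-\xi)/|x|$ in $J(K)\otimes\R\cong\R^r$ at mutual distances greater than $\sqrt{0.1}$. Comparing volumes of balls, there are at most $(1+2\sqrt{10})^r\le8^r$ of them. If $r=1$ there are only two unit vectors.

In Corollary~\ref{effective} we have $|\scal xy|=|x||y|$ for every $x\in X(K)$, because the rank is one. Theorem~\ref{explicit}\,\eqref{ex1} with $\theta=1$ then excludes $|x|\ge\frac32g|y|$.

\end{document}
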